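\documentclass[11pt]{article}
\usepackage[a4paper, margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bn}{\mathbf{n}}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{Orthogonal projections and subfields over arbitrary finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $q=p^\nu$ and let $E\subset\F_q^2$ with $|E|=kN$, where $2\le k\le N\le q/2$. We show that the largest possible number of directions in which $E$ has a projection of size at most $N$ is
\[
\frac Nk+\max_h\, h^{\lfloor\log_hN\rfloor-\lceil\log_hk\rceil+1},
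\]
where $h$ runs over the orders of the proper subfields of $\F_q$, up to changing $k$, $N$ and the bound by a factor $L$. This factor is bounded in terms of $\nu$, and it is $N^{o(1)}$ uniformly over all finite fields. A sharp estimate was previously available when $N$ is smaller than the characteristic, from the Szemer\'edi--Trotter theorems of Lewko and of Miao and Xie. Our result shows, for example, that the bound in Chen's conjecture holds up to $N^\epsilon$ over $\F_{2^\nu}$ for prime $\nu$. The proof reduces the problem to additive subgroups of $\F_q^2$, for which we establish a Kneser-type theorem.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns exceptional sets of projections in the plane over a finite field that need not be prime. Throughout, $q=p^\nu$, where $p$ is any prime. For a direction $V\in G(1,\F_q^2)$, let $\pi^V\colon\F_q^2\to\F_q^2/V$ be the quotient map. For $E\subset\F_q^2$ and $N\ge1$, put
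\[
T(E,N)=\{V\in G(1,\F_q^2):|\pi^V(E)|\le N\}.
\]
Two projections determine a point, so $|T(E,N)|\le1$ if $|E|>N^2$. In the remaining range the basic estimate is due to Chen. He stated it for prime fields, and we recall a general proof in Section~\ref{sec:main}.

\begin{theorem}[Chen, \cite{chen}]\label{th:chen}
If $|E|\ge2N$ and $N\le q/2$, then $|T(E,N)|\le2\min\{N,\,qN/|E|\}$.
\end{theorem}

Chen conjectured that over prime fields the correct bound\footnote{We write $A\ll B$ if $A\le CB$ for a constant $C$ that depends only on the parameters shown as subscripts.} is $|T(E,N)|\ll N^2/|E|$. For $|E|=p^a\le p$ and $N=p^s$, Lund, Pham and Vinh \cite{LPV} obtained the bound $\min\{p^{6s-3a},p^{5s/2-a},p^s\}$. The conjecture has since been settled by the following theorem, which Miao and Xie \cite{MX} proved independently for prime fields.

\begin{theorem}[Lewko, \cite{lewko}]\label{th:lewko}
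Over a field of characteristic $p$, any finite sets $\mathcal P$ of points and $\mathcal L$ of lines in the plane satisfy
\[
I(\mathcal P,\mathcal L)\ll(|\mathcal P||\mathcal L|)^{2/3}+|\mathcal P|+|\mathcal L|+|\mathcal P||\mathcal L|/p .
\]
\end{theorem}

The last term involves $p$ rather than $q$. As a result, Theorem~\ref{th:lewko} yields the conjectured bound when $N$ is at most a small multiple of $p$, and yields nothing when $N\ge p$. In the latter range the conjectured bound can fail because of subfields. Lund, Pham and Vinh \cite{LPV} asked when Theorem~\ref{th:chen} can be improved over a general finite field. The only improvements we know of for $p\le N<|E|\le N^2$ are small power savings of sum-product type, for sets that avoid subfields (see, for example, \cite{LRN}).

Our main result answers this question in the whole range, with no hypothesis on $E$. Define
\[
\Phi_h(k,N)=h^{\lfloor\log_hN\rfloor-\lceil\log_hk\rceil+1},\qquad
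\Phi(k,N)=\frac Nk+\max_h\Phi_h(k,N).
\]
The maximum is over the orders $h$ of the proper subfields of $\F_q$, and it is $0$ if $q$ is prime.

\begin{theorem}\label{th:main}
There is an absolute constant $C$ with the following property. Let $2\le k\le N\le q/2$, and put
\[
D=1+\lfloor\log_pN\rfloor,\qquad L=\min\bigl\{(2D)^{CD},\,(pD)^{C\sqrt D}\bigr\}.
\]
\begin{enumerate}
\item Every $E\subset\F_q^2$ with $|E|=kN$ satisfies $|T(E,N)|\le L\,\Phi(k/L,\,LN)$.
\item There is a set $E\subset\F_q^2$ with $|E|\ge kN/8$ and $|T(E,N)|\ge\Phi(k,N)/8$.
\end{enumerate}
\end{theorem}

Since $D\le\nu$, we have $L\ll_\nu1$. We also have $\log L\ll(\log N)^{3/4}$ for every $q$: use the first expression for $L$ when $\log p\ge(\log N)^{1/3}$, and the second otherwise. This leads to two simpler statements.

\begin{corollary}\label{cor}
\begin{enumerate}
\item Fix $\nu$ and $0<a/2\le s<\min\{a,\nu\}$. If $|E|\ge p^a$, then $|T(E,p^s)|\ll_{\nu,a,s}p^\theta$, where
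\[
\theta=\max\Bigl\{2s-a,\ \max_{m\mid\nu,\ m<\nu}m\Bigl(\Bigl\lfloor\frac sm\Bigr\rfloor-\Bigl\lceil\frac{a-s}m\Bigr\rceil+1\Bigr)\Bigr\}.
\]
\item Let $h_0$ be the order of the largest proper subfield of $\F_q$, with $h_0=1$ if $q$ is prime. If $2N\le|E|\le N^2$ and $N\le q/2$, then $|T(E,N)|\ll_\epsilon h_0N^{2+\epsilon}/|E|$ for every $\epsilon>0$.
\end{enumerate}
\end{corollary}

By the second part of Theorem~\ref{th:main}, the exponent $\theta$ is attained by sets of size $\gg p^a$. It equals Chen's exponent $s$ exactly when $s$ is a multiple of a proper divisor $m$ of $\nu$ and $a\le s+m$. Here are three cases with $|E|=q$, in none of which Theorem~\ref{th:lewko} applies.
\[
\begin{array}{c|c|c|c}
q&N&\text{Theorem~\ref{th:chen}}&\text{Corollary~\ref{cor}}\\ \hline
p^2&p^{3/2}&p^{3/2}&p\\
p^3&p^{7/4}&p^{7/4}&p^{1/2}\\
2^\nu,\ \nu\text{ prime}&q^{3/5}&q^{3/5}&q^{1/5+\epsilon}
\end{array}
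\]

Theorem~\ref{th:main} follows from two structure theorems. For a slope $\sigma\in\F_q$, write $\pi_\sigma(x,y)=y-\sigma x$. The first theorem says that a set violating the prime field bound produces an additive subgroup with nearly the same parameters.

\begin{theorem}\label{th:linearize}
Let $k,N,L$ be as in Theorem~\ref{th:main}, with $C$ sufficiently large, and let $|E|=kN$. Suppose that $T\subset\F_q$ is a set of $r\ge LN/k$ slopes with $|\pi_\sigma(E)|\le N$ for all $\sigma\in T$. Then there is an additive subgroup $\Lambda\subset\F_q^2$ such that at least $r/2$ slopes $\sigma\in T$ satisfy
\[
|\Lambda\cap\ker\pi_\sigma|\ge\max\{2,k/L\}\qquad\text{and}\qquad|\pi_\sigma(\Lambda)|\le LN.
\]
\end{theorem}

The second theorem treats subgroups, and it loses only a factor of $2$.

\begin{theorem}\label{th:subgroup}
Let $\Lambda\subset\F_q^2$ be an additive subgroup of order $p^{\alpha+\omega}$, where $\alpha\ge1$. Let $T\subset\F_q$ be a set of at least two slopes $\sigma$ with $|\Lambda\cap\ker\pi_\sigma|=p^\alpha$. Then there is a divisor $m$ of $\nu$ such that
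\[
|T|<2\,p^{\,m(\lfloor\omega/m\rfloor-\lceil\alpha/m\rceil+1)}.
\]
\end{theorem}

Suppose that $U,V\subset\F_q$ are $\F_p$-subspaces, that $W$ is the span of their products, and that $\Lambda=U\times W$ and $T=V$. Then Theorem~\ref{th:subgroup} becomes a numerical form of the theorem of Hou, Leung and Xiang \cite{HLX}, which is the analogue of Kneser's theorem for field extensions.

\paragraph{Main ideas of the proofs.}
We start from the interpolation argument of Lewko \cite{lewko}, in which the slope is a third variable; Miao and Xie \cite{MX} use the same lifting. That argument breaks down when the interpolating polynomial has an inseparable factor. We show that some such factor is a polynomial of low degree in $x^\tau$, $y^\tau$, the slope and the intercept, where $\tau$ is a large power of $p$. We then pass to a multiple of it whose exponents have small digits, so that different Frobenius powers of a variable behave like independent variables. The linear part of this multiple at a point of $E$ is an additive polynomial, and it defines $\Lambda$. A precedent for deducing linearity from a lacunary polynomial is the work of Blokhuis, Ball, Brouwer, Storme and Sz\H{o}nyi \cite{BBBSS} on the direction problem.

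For Theorem~\ref{th:subgroup} we use a generic alternating form, as Lov\'asz \cite{lovasz} did for matroid parity. It produces a short set on which a certain submodular function vanishes. The subfield is then found by an argument in the style of Hamidoune's isoperimetric method, which was applied to field extensions by Bachoc, Serra and Z\'emor \cite{BSZ}.

We close with two remarks. First, let $A,B\subset\F_q$ and $Z\subset\F_q^*$ be nonempty. Applying Corollary~\ref{cor} to $B\times A$, we find $c\in Z$ with
\[
|A+cB|^{1+\epsilon}\gg_\epsilon\min\bigl\{(|A||B||Z|/h_0)^{1/2},\,|A||B|,\,q\bigr\}.
\]
In particular, $|A+AA|\gg_\epsilon|A|^{3/2-\epsilon}$ whenever $q=2^\nu$, $\nu$ is prime and $|A|\le q^{2/3}$.

Second, we expect that $L$ can be replaced by an absolute constant, but we do not prove this when $\nu$ is unbounded. Our argument also uses that the lines come in parallel families, so it does not give an incidence theorem for arbitrary lines over $\F_q$.

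\section{Proof of the structure theorems (Theorems \ref{th:linearize} and \ref{th:subgroup})}

\subsection{Proof of Theorem \ref{th:linearize}}

We prove the theorem separately for each of the two expressions defining $L$. The two proofs share everything up to Proposition~\ref{prop:extract}. Recall that $k\le N$, and that $r\le2N$ by Theorem~\ref{th:chen}. We fix $0<\eta\le1/100$, to be chosen later, and assume that
\begin{equation}\label{eq:hyp}
kr\ge200\eta^{-2}N.
\end{equation}
In particular $k,r\ge100\eta^{-2}$.

\subsubsection*{The inseparable factor}

Let $\K$ be the algebraic closure of $\F_q$, and write $w=y-zx$. For $F\in\K[x,y,z]$, we call the line $y=\sigma x+b$ an \emph{$F$-line} if $F(x,\sigma x+b,\sigma)$ is the zero polynomial. For $P\in\F_q^2$, let $\ord_PF$ be the order of vanishing at $t=0$ of $F(P+t(1,z),z)\in\K[z][t]$.

If $\ord_PF\ge\mu$, then $F$ lies in the ideal of $\K(z)[x,y]$ generated by $w-w(P)$ and $(x-x(P))^\mu$. This ideal has colength $\mu$. Hence, if $F_1,F_2$ are coprime in $\K(z)[x,y]$, B\'ezout's theorem gives
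\begin{equation}\label{eq:bezout}
\sum_P\min\{\ord_PF_1,\ord_PF_2\}\le\deg_{x,y}F_1\cdot\deg_{x,y}F_2 .
\end{equation}

\begin{lemma}\label{lem:G}
There are an irreducible $G\in\K[x,y,z]$ of degree $d\le3N/\eta$ in $(x,y)$, a power $\tau$ of $p$ with $r/2<\tau\le d$, and a set $E'\subset E$ with $|E'|\ge\eta kd/6$, such that the following hold.
\begin{enumerate}
\item[(a)] Every $P\in E'$ has $G(P,z)\equiv0$ and lies on at least $0.88r$ $G$-lines with slope in $T$. There are at most $d$ $G$-lines of any given slope.
\item[(b)] $G=Q_0(x^\tau,y^\tau,z,w)$, where $Q_0$ has total degree at most $d/\tau$ in its first two variables and at most $\eta r$ in its last two.
\item[(c)] If $F\in\K[x^\tau,w,z]$ is not divisible by $G$, then $F(P,z)\equiv0$ for at most $d\deg_{x,y}F/\tau$ points $P\in E'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $e=\eta r$ and $d_0=\lceil2N/\eta\rceil\le3N/\eta$. Consider polynomials of degree at most $d_0$ in $(x,y)$ and at most $e$ in $z$. They form a space of dimension greater than $e\binom{d_0+2}2>Nr(d_0+1)$. At most $Nr$ lines with slope in $T$ meet $E$, and each imposes $d_0+1$ linear conditions. So there is a nonzero $F$ in this space for which all of them are $F$-lines.

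Let $G_1,G_2,\dots$ be the distinct irreducible factors of $F$ that involve $x$ or $y$. Let $G_i$ have degree $d_i$ in $(x,y)$ and $e_i$ in $z$. The remaining factors account for at most $e$ slopes. For $P\in E$, let $r_i(P)$ be the number of $G_i$-lines through $P$ with slope in $T$, and put $\mu_i(P)=\max\{0,r_i(P)-e_i\}$. Then $\sum_i\mu_i(P)\ge r-2e$. The coefficient of $t^n$ in $G_i(P+t(1,z),z)$ has degree at most $e_i+n$ and at least $r_i(P)$ roots. Therefore $\ord_PG_i\ge\mu_i(P)$.

Let $i(P)$ maximize $\mu_i(P)$. Applying \eqref{eq:bezout} to all pairs of factors, we get
\[
\sum_{P\in E}\sum_{i\ne i(P)}\mu_i(P)\le d_0^2/2 .
\]
By \eqref{eq:hyp}, the inner sum exceeds $r/10$ for at most $5d_0^2/r\le|E|/2$ points. The other points have $\mu_{i(P)}(P)\ge0.88r$. Since $\sum d_i\le d_0$, there is an $i$ such that at least $|E|d_i/(2d_0)\ge\eta kd_i/6$ of them have $i(P)=i$. Let $E'$ be the set of these points, and let $G=G_i$ and $d=d_i$. Since $G$ is irreducible, $G(x,y,\sigma)\ne0$ for every $\sigma$, and (a) follows. By \eqref{eq:hyp} we have $|E'|\ge2$ and $|E'|r>11d^2$.

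Write $G$ in the coordinates $(x,w,z)$. It involves $x$, since otherwise it would be divisible by $w-y(P)+zx(P)$ for every $P\in E'$. Let $\tau\le d$ be the largest power of $p$ with $G\in\K[x^\tau,w,z]$. Then $G'=\partial G/\partial(x^\tau)$ is nonzero and coprime to $G$, and $\ord_PG'\ge0.88r-\tau$ for $P\in E'$. If $\tau\le r/2$, then \eqref{eq:bezout} gives $0.38r|E'|\le d^2$, a contradiction. So $\tau>r/2$.

Since $w^\tau=y^\tau-z^\tau x^\tau$, we can write $G=\sum_{n<\tau}w^nF_n(x^\tau,y^\tau,z)$. Every monomial $x^iy^j$ of the $n$th summand has $(i\bmod\tau)+(j\bmod\tau)=n$, so different summands cannot cancel. Hence, for each nonzero $F_n$, we have $n+\deg_zF_n\le e$, and $F_n$ has degree at most $d/\tau$ in its first two variables. This proves (b).

Finally, if $F\in\K[x^\tau,w,z]$ and $F(P,z)\equiv0$, then $\ord_PF\ge\tau$. The same applies to $G$, so (c) follows from \eqref{eq:bezout}.
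\end{proof}

Put $k'=\eta k/1000\ge10$ and $r'=r/2<\tau$. Note that $dk'\le0.006|E'|$. A \emph{flag} is a pair $(P,\sigma)\in E'\times T$, and its line is the line through $P$ of slope $\sigma$. A flag is \emph{heavy} if its line is a $G$-line containing at least $k'$ points of $E'$. At most $rdk'$ flags have a $G$-line and are not heavy. So a proportion at least $0.87$ of the flags are heavy.

\subsubsection*{Digit variables}

A \emph{system} is a pair of finite sets $I,J$ of nonnegative integers, with $p^i\le k'$ for $i\in I$ and $p^j\le r'$ for $j\in J$. We regard $I$ and $J$ as disjoint index sets. To $i\in I$ we attach a pair of variables $X_i,Y_i$, and to $j\in J$ a pair $z_j,w_j$. The \emph{lift} of a polynomial $Q$ over $\K$ in these variables is obtained by substituting
\[
X_i=x^{\tau p^i},\qquad Y_i=y^{\tau p^i},\qquad z_j=z^{p^j},\qquad w_j=(y-zx)^{p^j}.
\]
The value of $Q$ at a flag is the value of its lift. We call $(x^{\tau p^i})_{i\in I}$ the \emph{$I$-point} of $x$, and $(\sigma^{p^j})_{j\in J}$ the \emph{$J$-point} of $\sigma$.

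The \emph{capacity} of $i\in I$ is $g_i=p^{i'-i}$, where $i'$ is the next element of $I$. For the last element we put $g_i=k'/p^i$. The capacities $g_j$ are defined in the same way, with $r'$ in place of $k'$. For any index $v$, let $\delta_v=\delta_v(Q)$ be the total degree of $Q$ in the pair attached to $v$. We say that $Q$ has \emph{slack $S$} if $\delta_v\le g_v/S$ for all $v$. A \emph{relation} is a nonzero $Q$ whose lift is divisible by $G$.

\begin{lemma}\label{lem:carry}
Let $S>1$.
\begin{enumerate}
\item[(a)] A nonzero polynomial in the $X_i$ with slack $S$ vanishes at the $I$-points of at most $3k'/S$ elements of $\K$. The same holds for the $z_j$, with $J$-points and $3r'/S$.
\item[(b)] A nonzero polynomial with slack $S$ that is not a relation vanishes at a proportion at most $3/S$ of the flags.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\delta_i<g_i$, substituting $X_i=t^{p^i}$ sends distinct monomials to distinct powers of $t$. The resulting degree is at most $\sum_ig_ip^i/S\le3k'/S$. The same argument applies to the $z_j$, and (a) follows.

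In (b), the lift lies in $\K[x^\tau,w,z]$ and has degree at most $3(\tau k'+r')/S\le6\tau k'/S$ in $(x,y)$. By Lemma~\ref{lem:G}(c), it vanishes identically in $z$ for at most $6dk'/S\le|E'|/S$ points of $E'$. For every other point it has at most $3r'/S$ roots.
\end{proof}

In particular, a polynomial with slack $10$ that vanishes at $k'/2$ $I$-points, or at $r'/2$ $J$-points, is zero.

For a line $\ell\colon y=\sigma x+b$ and a point $P=(x,y)$, define
\[
Q|_\ell=Q\bigl(X_i,\ \sigma^{\tau p^i}X_i+b^{\tau p^i},\ \sigma^{p^j},\ b^{p^j}\bigr),\qquad
Q|_P=Q\bigl(x^{\tau p^i},\ y^{\tau p^i},\ z_j,\ y^{p^j}-z_jx^{p^j}\bigr).
\]
These are polynomials in the $X_i$ and in the $z_j$, respectively. Suppose that $Q$ is a relation with slack greater than $1$. By Lemma~\ref{lem:carry}(a), we have $Q|_\ell=0$ for every $G$-line $\ell$, and $Q|_P=0$ for every $P\in E'$. Differentiating gives
\begin{equation}\label{eq:first}
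\bigl(Q_{X_i}+\sigma^{\tau p^i}Q_{Y_i}\bigr)\big|_\ell=0,\qquad
\bigl(Q_{z_j}-x^{p^j}Q_{w_j}\bigr)\big|_P=0 .
\end{equation}

A relation is \emph{minimal} if none of its Hasse derivatives of positive order is a relation. Every relation can be made minimal by differentiating, and this increases no $\delta_v$. A relation is \emph{reduced} if each pair contains a variable in which its first partial derivative is nonzero. To reduce a relation, we repeat two operations. If $Q$ does not involve the pair $v$, we delete $v$. If it involves the pair only through $p$th powers, we replace $v$ by $v+1$, which divides $\delta_v$ and $g_v$ by $p$. These operations preserve the lift, minimality and any slack greater than $1$. A reduced relation has $\delta_v\ge1$ for all $v$, and $I\cup J\neq\emptyset$.

\subsubsection*{Extracting a subgroup}

In this part, $Q$ is a minimal reduced relation with slack $S\ge1000H$, where $H$ is an integer with $|I|,|J|\le H$.

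Call a heavy flag \emph{regular} if all the $Q_{Y_i}$ and $Q_{w_j}$ are nonzero there. Choose a nonzero first partial derivative of $Q$ in each pair. None of these is a relation. By \eqref{eq:first}, a heavy flag at which they are all nonzero is regular. So Lemma~\ref{lem:carry}(b) shows that a proportion at least $0.86$ of the flags are regular.

Fix $P_0\in E'$ such that the set $T_0=\{\sigma:(P_0,\sigma)\text{ is regular}\}$ has at least $0.86r$ elements. Every point of $E'$ then lies on at least $r'$ $G$-lines with slope in $T_0$. Define rational functions of the $z_j$ by
\[
R_i=-\frac{Q_{X_i}|_{P_0}}{Q_{Y_i}|_{P_0}}=\frac{A_i}{B_i},
\]
where the last fraction is in lowest terms. Write $\partial_j=\partial/\partial z_j$ and $\deg_jR_i=\max\{\deg_{z_j}A_i,\deg_{z_j}B_i\}\le\delta_j$. By \eqref{eq:first}, at the $J$-point of any $\sigma\in T_0$ we have $B_i\ne0$ and $R_i=\sigma^{\tau p^i}$.

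We shall use the following conditions on $Q$.
\begin{itemize}
\item[(A)] $\delta_v\le p/S$ for every index $v$.
\item[(B1)] $\delta_i\deg_jR_i\le g_j/(20H)$ for all $i\in I$ and $j\in J$.
\item[(B2)] $\delta_j\le g_i/(20H)$ whenever $\partial_jR_i\ne0$.
\end{itemize}

\begin{lemma}\label{lem:affine}
Assume (A) or (B1). Let $(P_1,\sigma)$ be a regular flag with $\sigma\in T_0$, and let $\ell$ be its line. Let $\gamma_{ji}$ be the value of $-(\partial_jR_i)\,Q_{Y_i}/Q_{w_j}$ at this flag. Then there are at least $k'/2$ points $P\in E'\cap\ell$ for which $u=x(P)-x(P_1)$ satisfies
\[
u^{p^j}=\sum_{i\in I}\gamma_{ji}\,u^{\tau p^i}\qquad\text{for all }j\in J.
\]
\end{lemma}

\begin{proof}
Expand $Q(X_i+B_it_i,\,Y_i+A_it_i,\,z_j,\,w_j)=\sum_{\bn}Q_{\bn}t^{\bn}$. We consider all $\bn$ under (B1), and those with $|\bn|\le2$ under (A). In either case
\[
\delta_j(Q_{\bn})\le\delta_j+\sum_in_i\deg_jR_i\le g_j/10 .
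\]
If $\ell'$ is a $G$-line with slope in $T_0$, then $Q_{\bn}|_{\ell'}=0$, because $Q|_{\ell'}=0$ and $A_i/B_i$ is the corresponding power of the slope. So for every $P\in E'$, the polynomial $Q_{\bn}|_P$ vanishes at $r'$ $J$-points and is zero. Thus $Q_{\bn}$ satisfies the second identity in \eqref{eq:first}.

Fix $j$. Put $b=Q_{z_j}|_\ell$, $c=Q_{w_j}|_\ell$ and $c_i=Q_{Y_i}|_\ell$, and let $\rho_i$ be the value of $\partial_jR_i$ at the $J$-point of $\sigma$. Let $(x,y)\in E'\cap\ell$, and let $X$ be the $I$-point of $x$. We write out the identities just obtained by the chain rule, using $Q_{X_i}=-R_iQ_{Y_i}$ on $\ell$ and putting $s_i=B_it_i$. The result is
\begin{equation}\label{eq:shift}
b(X+s)+\sum_i\rho_is_i\,c_i(X+s)=x^{p^j}c(X+s).
\end{equation}
Under (B1) this is an identity of polynomials in $s$. Under (A) it holds modulo terms of degree at least $3$ in $s$. In both cases $b(X)=x^{p^j}c(X)$.

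Assume (B1). Let $X^1$ be the $I$-point of $x(P_1)$, and take $s=X^1-X$ in \eqref{eq:shift}. Subtracting $b(X^1)=x(P_1)^{p^j}c(X^1)$ and dividing by $c(X^1)$ gives the required equation for every point of $E'\cap\ell$.

Now assume (A), so that $p\ge S$. Eliminating $x^{p^j}$ from \eqref{eq:shift} gives
\[
c(X)\Bigl(b(X+s)+\sum_i\rho_is_i\,c_i(X+s)\Bigr)\equiv b(X)\,c(X+s)
\]
modulo terms of degree at least $3$ in $s$. The coefficients are polynomials in $X$ with slack $S/2$, and the congruence holds at $k'$ $I$-points. So it holds identically in $X$. With $\xi=b/c$, it reads
\[
\xi(X+s)+\sum_i\rho_is_i\,(c_i/c)(X+s)\equiv\xi(X).
\]
The terms linear in $s$ give $\xi_{X_i}=-\rho_ic_i/c$. The quadratic terms then give $(\frac12-1)\sum_{i,i'}\xi_{X_iX_{i'}}s_is_{i'}=0$, so all second partial derivatives of $\xi$ vanish.

A rational function with zero gradient is constant if its numerator and denominator have degree less than $p$ in each variable. Applying this to $-\rho_ic_i/c$, we get $\xi_{X_i}=\gamma_{ji}$. Applying it again, we see that $\xi-\sum_i\gamma_{ji}X_i$ is constant. Since $x^{p^j}=\xi(X)$ whenever $c(X)\ne0$, the required equation fails for at most $3k'/S$ points of $E'\cap\ell$. Summing over $j$, we lose fewer than $k'/2$ points.
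\end{proof}

\begin{proposition}\label{prop:extract}
Assume (A), or assume both (B1) and (B2). Then there is an additive subgroup $\Lambda\subset\F_q^2$ such that at least $r/2$ slopes $\sigma\in T$ satisfy
\[
|\Lambda\cap\ker\pi_\sigma|\ge k'/2\qquad\text{and}\qquad|\pi_\sigma(\Lambda)|\le\tau\max_{i\in I\cup\{0\}}p^i .
\]
\end{proposition}

\begin{proof}
Let $\widetilde Q$ be obtained from $Q$ by substituting $w_j=y_j-z_jx_j$, where $x_j,y_j$ are new variables. For $P=(x,y)$, let $[P]$ be the vector with coordinates
\[
x_j=x^{p^j},\qquad y_j=y^{p^j},\qquad X_i=x^{\tau p^i},\qquad Y_i=y^{\tau p^i}.
\]
The map $P\mapsto[P]$ is additive. Let $f$ be the gradient of $\widetilde Q$ with respect to these coordinates, taken at $[P_0]$. It is a vector of at most $4H$ polynomials in the $z_j$, each of degree at most $\delta_j$ in $z_j$. Define
\[
\Lambda=\{P\in\F_q^2: f\cdot[P]\text{ is the zero polynomial}\}.
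\]

Let $\sigma\in T_0$, and evaluate $f\cdot[P]$ at the $J$-point of $\sigma$. By \eqref{eq:first}, every $b\in\pi_\sigma(\Lambda)$ satisfies
\[
\sum_jQ_{w_j}b^{p^j}+\sum_iQ_{Y_i}b^{\tau p^i}=0,
\]
where the derivatives are taken at $(P_0,\sigma)$. The coefficients are nonzero, and the exponents are distinct because $p^j<\tau$. This gives the bound on $|\pi_\sigma(\Lambda)|$.

Take the $\gamma_{ji}$ of Lemma~\ref{lem:affine} for the flag $(P_0,\sigma)$. For $u=(u_i)_{i\in I}$, let $\psi(u)$ be the vector with
\[
x_j=\sum_i\gamma_{ji}u_i,\qquad y_j=\sigma^{p^j}x_j,\qquad X_i=u_i,\qquad Y_i=\sigma^{\tau p^i}u_i .
\]
By that lemma, there are at least $k'/2$ $I$-points $u$ for which $\psi(u)=[P-P_0]$, with $P\in E'$ and $P-P_0\in\ker\pi_\sigma$. For each of them,
\begin{equation}\label{eq:chord}
\widetilde Q\bigl([P_0]+\psi(u),(z_j)\bigr)=Q|_P=0 .
\end{equation}
It remains to show that $f\cdot\psi(u)=0$ identically, for at least $r/2$ slopes $\sigma\in T_0$. The differences $P-P_0$ then lie in $\Lambda\cap\ker\pi_\sigma$.

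Assume (B1) and (B2). The left side of \eqref{eq:chord} has degree in $u_i$ at most $\delta_i+\sum_{j:\gamma_{ji}\ne0}\delta_j\le g_i/10$. So it vanishes identically in $u$, and its linear part is $f\cdot\psi(u)$.

Now assume (A). Differentiate the left side of \eqref{eq:chord} at most $4H$ times in the $z_j$, and evaluate at the $J$-point of $\sigma$. At that point the $w_j$ do not depend on $u$, and each differentiation contributes at most one factor $x_j$. So the result has degree at most $\delta_i+4H\le g_i/10$ in $u_i$, and it vanishes identically. Taking its linear part, we get
\begin{equation}\label{eq:jets}
(\partial^{\bn}f)\cdot\psi(u)=0\quad\text{at the $J$-point of $\sigma$, for all }|\bn|\le4H .
\end{equation}

We finish with the usual Wronskian argument. Let $\mathcal V$ be the span of the coefficient vectors of $f$, and let $n=\dim\mathcal V\le4H$. Over the field of rational functions in the $z_j$, consider the span of the derivatives of $f$ up to a given order. It grows strictly with the order until it contains all the derivatives. All degrees are less than $p$, so by Taylor's formula it then contains $\mathcal V$. Hence some $n$ derivatives of order less than $n$ are linearly independent.

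A nonzero $n\times n$ minor of these derivatives has slack $S/(4H)$. So it vanishes at the $J$-points of at most $12Hr'/S<0.01r$ slopes. For every other $\sigma\in T_0$, the values of these derivatives span $\mathcal V$. By \eqref{eq:jets}, $\psi(u)$ is then orthogonal to $\mathcal V$, so $f\cdot\psi(u)=0$.
\end{proof}

\subsubsection*{The bound $L=(2D)^{CD}$}

Put $H=D$, $S=1000D$, $M=(2S)^{4D}$ and $\eta=1/(32MS)$. For large $C$, the hypothesis $kr\ge LN$ implies $kr\ge10^5MS\eta^{-2}N$, and hence \eqref{eq:hyp}. Let $K_1=\lfloor8Md/\tau\rfloor$ and $K_2=\lfloor8M\eta r\rfloor$. Since $d/\tau\le6N/(\eta r)$, we have $2K_1\le k'/S$ and $2K_2\le r'/S$. Note also that $k',r'\le N<p^D$.

Consider polynomials in $X,Y,z,w$ of degree at most $K_1$ in each of $X,Y$ and at most $K_2$ in each of $z,w$. The multiples of $Q_0$ form a subspace of relative dimension at least $(1-\frac1{8M})^4\ge1-\frac1{2M}$.

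Call an exponent \emph{small} if all its base $p$ digits are at most $(p-1)/(2S)$. Dividing each digit by $2S$ and rounding down sends an integer below $p^D$ to a small one that is no larger. This map is at most $(2S)^D$-to-one. So the monomials with four small exponents span a subspace of relative dimension at least $1/M$, and this subspace contains a nonzero multiple of $Q_0$.

Write the exponents of this multiple in base $p$. It becomes a relation in the system $I=\{i:p^i\le k'\}$, $J=\{j:p^j\le r'\}$. It has slack $S$ and satisfies (A), and $|I|,|J|\le D$. We make it minimal and reduced, after which $p^i\le K_1$ for all $i\in I$. Proposition~\ref{prop:extract} now gives a subgroup with
\[
|\Lambda\cap\ker\pi_\sigma|\ge\eta k/2000\ge5,\qquad|\pi_\sigma(\Lambda)|\le\tau K_1\le24MN/\eta
\]
for at least $r/2$ slopes. As $M$ and $1/\eta$ are $(2D)^{O(D)}$, this proves Theorem~\ref{th:linearize} with $L=(2D)^{CD}$.

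\subsubsection*{The bound $L=(pD)^{C\sqrt D}$}

When $p$ is small we cannot afford a loss in every digit, so we choose the system adaptively. Put
\[
H=\lceil\sqrt D\,\rceil,\qquad M=40H,\qquad S_1=(pM)^{10H},\qquad S_0=S_1(20pM)^H,\qquad\eta=\frac1{2S_0}.
\]
For large $C$ we have $kr\ge6000S_0\eta^{-2}N$. Then \eqref{eq:hyp} holds, and $Q_0$ is a relation with slack $S_0$ in the system $I=J=\{0\}$.

For a reduced relation with slack $S_1$, every capacity is at least $S_1$. The product of the capacities over $I$, or over $J$, is at most $N<p^{H^2}$. Hence $|I|,|J|\le H$. Put $\Delta(Q)=\prod_v\delta_v(Q)$, a positive integer.

\begin{lemma}\label{lem:cut}
Let $Q$ be a minimal reduced relation with slack $S\ge S_1$, for which (B1) or (B2) fails. Then there is a minimal reduced relation $Q^*$, in some system, with slack $S/(20pM)$ and $\Delta(Q^*)\le p^{-9H}\Delta(Q)$. Moreover, passing from $Q$ to $Q^*$ multiplies $\max_{i}\delta_ip^i$ by at most $M$.
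\end{lemma}

\begin{proof}
If (B1) fails, let $v=i\in I$ be an index at which it fails, and put $\lambda=\max_j\deg_jR_i/g_j$. Otherwise, let $v=j\in J$ be an index at which (B2) fails, and put $\lambda=\max\{1/g_i:\partial_jR_i\ne0\}$. In both cases
\[
\lambda\le1/S\qquad\text{and}\qquad20H\delta_v\lambda>1 .
\]
Let $p^n$ be the least power of $p$ that exceeds $M/(S\lambda)$. Then $1<p^n\le pM/(S\lambda)<\delta_v$.

Consider polynomials whose degree in each variable is at most $20H$ times the degree of $Q$ in the corresponding pair. The multiples of $Q$ form a subspace of relative dimension at least $(1-\frac1{20H})^{4H}\ge\frac45$. In at least a quarter of the monomials, both exponents of the pair $v$ have residue less than $p^n/2$ modulo $p^n$. So some nonzero multiple of $Q$ uses only such monomials.

Add the index $v+n$ to the system, and rewrite this multiple using the new pair for the $p^n$th powers of the pair $v$. Then differentiate to obtain a minimal relation $Q'$. Its degree is less than $p^n$ in the pair $v$. Its degree is at most $M\delta_v/p^n$ in the pair $v+n$, and at most $M\delta_{v'}$ in any other pair $v'$. Thus $Q'$ has slack greater than $1$, and it satisfies \eqref{eq:first}.

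Suppose that $Q'$ involves the pair $v+n$. Raise this index to $v+n'$, with $n'\ge n$, so that some first partial derivative $F$ of $Q'$ in the pair $v+n'$ is nonzero. Then $F$ is not a relation, and it has slack $S/M$ when rewritten in the original system. So it vanishes at a proportion at most $3M/S$ of the flags. We claim that
\begin{equation}\label{eq:gap}
p^{n'}\lambda>1/20 .
\end{equation}
Assume that this is false.

\emph{Case $v=i\in I$.} Choose a flag $(P_1,\sigma)$ at which $F\ne0$, and put
\[
A'=-Q'_{X_{i+n'}}\big|_{P_1},\qquad B'=Q'_{Y_{i+n'}}\big|_{P_1}.
\]
These are not both zero, and their degree in $z_j$ is at most $Mg_j/S$. The point $P_1$ lies on $r'$ $G$-lines with slope in $T_0$. By \eqref{eq:first}, the polynomial $A'B_i^{p^{n'}}-B'A_i^{p^{n'}}$ vanishes at the $J$-points of these slopes. Its degree in $z_j$ is at most $(M/S+p^{n'}\lambda)g_j\le g_j/10$, so it is zero. Hence $R_i^{p^{n'}}=A'/B'$. Comparing degrees gives $p^{n'}\lambda\le M/S$, contrary to the choice of $n$.

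\emph{Case $v=j\in J$.} Here (B1) holds. Let $i_0$ attain the maximum that defines $\lambda$. The numerator of $\partial_jR_{i_0}$ has slack $S/2$. So, by Lemma~\ref{lem:carry}, there is a regular flag $(P_1,\sigma)$ with $\sigma\in T_0$ at which $F$ and $\partial_jR_{i_0}$ are both nonzero. Let $\ell$ be its line, and put
\[
b'=Q'_{z_{j+n'}}\big|_\ell,\qquad c'=Q'_{w_{j+n'}}\big|_\ell .
\]
By \eqref{eq:first}, $c'\ne0$. By Lemma~\ref{lem:affine}, there is a polynomial $\xi$ of degree one in the $X_i$ such that $x^{p^j}=\xi(X)$ at $k'/2$ points of $E'\cap\ell$. It involves $X_{i_0}$, and it involves $X_i$ only if $\partial_jR_i\ne0$. By \eqref{eq:first}, $b'-\xi^{p^{n'}}c'$ vanishes at the corresponding $I$-points. Its degree in $X_i$ is at most $(M/S+p^{n'}\lambda)g_i\le g_i/10$, so it is zero. Comparing degrees in $X_{i_0}$ gives $p^{n'}\le Mg_{i_0}/S=M/(S\lambda)$, again a contradiction.

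This proves \eqref{eq:gap}, so the capacity of $v$ is now greater than $1/(20\lambda)$. If $Q'$ does not involve the pair $v+n$, we delete that index. The capacity of $v$ is then $g_v\ge S\delta_v>1/(20\lambda)$. In both situations $Q'$ has slack $S/(20pM)$, because its degree in the pair $v$ is less than $pM/(S\lambda)$.

Let $Q^*$ be the reduction of $Q'$. The pair $v$, together with the pair $v+n'$ if present, contributes to $\Delta(Q^*)$ a factor of at most
\[
\frac{pM}{S\lambda}\max\{1,\,20M\delta_v\lambda\}\le\frac{pM^3}{S}\,\delta_v .
\]
Each of the other factors, of which there are at most $2H$, grows by at most $M$. Hence
\[
\Delta(Q^*)\le pM^{2H+3}S^{-1}\Delta(Q)\le p^{-9H}\Delta(Q).
\]
The last assertion of the lemma follows from the degree bounds for $Q'$.
\end{proof}

Make $Q_0$ minimal and reduced, and apply Lemma~\ref{lem:cut} for as long as (B1) or (B2) fails. The slack stays at least $S_1$ for $H$ steps. Initially $\Delta\le N^2<p^{2H^2}$, so the process stops after fewer than $H$ steps. The final relation satisfies (B1) and (B2), and $p^i\le M^Hd/\tau$ for all $i\in I$. Proposition~\ref{prop:extract} gives a subgroup with
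\[
|\Lambda\cap\ker\pi_\sigma|\ge\eta k/2000\ge5,\qquad|\pi_\sigma(\Lambda)|\le3M^HN/\eta
\]
for at least $r/2$ slopes. As $M^H$ and $1/\eta$ are $(pD)^{O(\sqrt D)}$, the proof of Theorem~\ref{th:linearize} is complete.\qed

\subsection{Proof of Theorem \ref{th:subgroup}}

We use the following form of Rado's theorem.

\begin{theorem}[Rado, \cite{rado}]\label{th:rado}
Let $\Pi_1,\dots,\Pi_n$ be subspaces of a vector space. One can choose linearly independent vectors, one from each $\Pi_i$, if and only if $\dim\sum_{i\in Y}\Pi_i\ge|Y|$ for every $Y\subset\{1,\dots,n\}$.
\end{theorem}

Define the integer $\beta$ by $2p^{\beta-1}\le|T|<2p^\beta$, so that $1\le\beta\le\nu$. It suffices to find $m\mid\nu$ with
\begin{equation}\label{eq:kneser}
\lceil\alpha/m\rceil+\lceil\beta/m\rceil-1\le\lfloor\omega/m\rfloor .
\end{equation}
If $\omega=\nu$ we take $m=\nu$, and if $\alpha+\beta-1\le\omega$ we take $m=1$. We assume from now on that neither holds.

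For an $\F_p$-subspace $A\subset\F_q$, let $\widehat A\subset\F_q^{\Z/\nu}$ be the $\F_q$-span of the vectors $(u^{p^i})_i$ with $u\in A$. It has the same dimension as $A$. By the Moore determinant, any $\dim A$ consecutive coordinates are independent on $\widehat A$. It follows that any $\nu-\dim A$ consecutive coordinates are independent on the orthogonal complement $\widehat A^\perp$. Both spaces are invariant under $(c_i)_i\mapsto(c_{i-1}^p)_i$. So on either space, the rank of a set of coordinates is unchanged by translating the set.

Similarly, let $\widehat\Lambda$ be the span of the vectors $(x^{p^i},y^{p^i})_i$ with $(x,y)\in\Lambda$, and denote its coordinates by $x_i,y_i$. For $\sigma\in T$, put
\[
U=\{u:(u,\sigma u)\in\Lambda\},\qquad W=\pi_\sigma(\Lambda).
\]
These spaces have dimensions $\alpha$ and $\omega$. For a finite set $Y\subset\Z$, let $\rho_1(Y)$ and $\rho_2(Y)$ be the ranks of the coordinates indexed by $Y$ on $\widehat U$ and on $\widehat W^\perp$, with indices read modulo $\nu$. Put
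\[
\kappa(Y)=\rho_1(Y)+\rho_2(Y)-|Y| .
\]

\begin{lemma}\label{lem:tight}
For some $\sigma\in T$ there is a nonempty set $Y\subset[\beta-1,\nu-1]$ with $\kappa(Y)\le0$.
\end{lemma}

\begin{proof}
Extend scalars to $\Omega=\F_q(\lambda_\beta,\dots,\lambda_{\nu-1})$, where the $\lambda_i$ are independent indeterminates. Let $s_0,\dots,s_{\beta-1}$ be the coordinates on $\Omega^\beta$. For $\zeta\in\Omega^\beta$, define an alternating form on $\widehat\Lambda\oplus\Omega^\beta$ by
\[
\Theta_\zeta=\sum_{i=\beta}^{\nu-1}\lambda_i\,x_i\wedge y_i+\sum_{j=0}^{\beta-1}s_j\wedge(y_j-\zeta_jx_j).
\]
The variable $\zeta_j$ occurs in only one row and the corresponding column of its matrix. So every principal Pfaffian has degree at most one in each $\zeta_j$.

Take a principal Pfaffian of the largest size that is not identically zero. Substituting $\zeta_j=z^{p^j}$ gives a nonzero polynomial of degree less than $2p^{\beta-1}\le|T|$. Hence there is $\sigma\in T$ such that $\Theta_\zeta$ has its maximal rank at $\zeta=(\sigma^{p^j})_j$. Fix this $\sigma$ and $\zeta$, and let $j=\beta-1$. The form $\partial\Theta_\zeta/\partial\zeta_j=-s_j\wedge x_j$ vanishes on the kernel of $\Theta_\zeta$, since otherwise perturbing $\zeta_j$ would increase the rank.

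Consider the space
\[
\mathcal K=\{(u,c)\in\widehat U\times\widehat W^\perp: c_i=\lambda_iu_i\text{ for }\beta\le i<\nu\}.
\]
Given $(u,c)\in\mathcal K$, take the vector of $\widehat\Lambda\oplus\Omega^\beta$ with $x_i=u_i$ and $y_i=\sigma^{p^i}u_i$ for all $i$, and with $s_i=c_i$ for $i<\beta$. Pairing it with $\Theta_\zeta$ gives the functional $\sum_{i=0}^{\nu-1}c_i(y_i-\sigma^{p^i}x_i)$. This functional vanishes on $\widehat\Lambda$ because $c\in\widehat W^\perp$. So the vector lies in the kernel of $\Theta_\zeta$, and therefore $c_ju_j'=c_j'u_j$ for all $(u,c),(u',c')\in\mathcal K$.

Thus $(u_j,c_j)$ does not map $\mathcal K$ onto $\Omega^2$. In other words, the functionals $u_j$, $c_j$ and $c_i-\lambda_iu_i$ for $\beta\le i<\nu$ are linearly dependent on $\widehat U\times\widehat W^\perp$. Let $\Pi_i$ be the span of the functionals $u_i$ and $c_i$. Since the $\lambda_i$ are generic, no independent choice can be made from the family $\Pi_j,\Pi_j,\Pi_\beta,\dots,\Pi_{\nu-1}$. By Theorem~\ref{th:rado}, some subfamily spans a space of dimension less than its size. If $Y$ is its set of indices, then $\rho_1(Y)+\rho_2(Y)<|Y|+1$.
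\end{proof}

Fix $\sigma$ as in Lemma~\ref{lem:tight}. The function $\kappa$ is submodular and translation invariant. Removing one element of a set increases $\kappa$ by at most one, and singletons have $\kappa=1$. Moreover, $\kappa\ge0$ on the subsets of any interval of $\alpha+\nu-\omega$ integers. Indeed, the first $\alpha$ of these coordinates are independent on $\widehat U$, and the others are independent on $\widehat W^\perp$. By our assumption, $\alpha+\nu-\omega\ge\nu-\beta+1$.

Let $n$ be least such that $[0,n]$ contains a nonempty set with $\kappa=0$. By Lemma~\ref{lem:tight}, $1\le n\le\nu-\beta$. Let $Y$ be the union of all such subsets of $[0,n]$. Submodularity gives $\kappa(Y)=0$, and the minimality of $n$ gives $0,n\in Y$.

Let $s$ be the least gap between consecutive elements of $Y$, and put $Z=Y\cup(Y+s)$. The set $Y\cap(Y+s)$ is a nonempty subset of $[s,n]$, so it has $\kappa\ge1$. By submodularity, $\kappa(Z)\le-1$. The set $Z\setminus\{n+s\}$ lies in $[0,n]$ and has $\kappa\le0$, so it is contained in $Y$. We conclude that
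\[
Y=\{0,s,2s,\dots,n\},\qquad Z=Y\cup\{n+s\},\qquad\rho_1(Z)=\rho_1(Y),\qquad\rho_2(Z)=\rho_2(Y).
\]
By translation invariance and induction, on both spaces the coordinates in $Y$ span all the coordinates indexed by multiples of $s$. Modulo $\nu$, these are the multiples of $m=\gcd(s,\nu)$. Counting the multiples of $m$ in $[0,\alpha-1]$ and in $[0,\nu-\omega-1]$, we obtain
\[
\Bigl\lceil\frac\alpha m\Bigr\rceil+\frac\nu m-\Bigl\lfloor\frac\omega m\Bigr\rfloor
\le\rho_1(Y)+\rho_2(Y)=\frac ns+1\le\frac\nu m-\Bigl\lceil\frac\beta m\Bigr\rceil+1 .
\]
This is \eqref{eq:kneser}, and Theorem~\ref{th:subgroup} follows.\qed

\section{Proof of the orthogonal projection theorem (Theorem \ref{th:main})}\label{sec:main}

We first recall the counting argument behind Chen's bounds.

\begin{proof}[Proof of Theorem \ref{th:chen}]
Let $n_V$ be the number of ordered pairs of points of $E$, not necessarily distinct, with the same image under $\pi^V$. Then $\sum_Vn_V=|E|^2+q|E|$. By the Cauchy--Schwarz inequality, $n_V\ge|E|^2/N$ for $V\in T(E,N)$, and $n_V\ge|E|^2/q$ for every $V$. Summing $n_V-|E|$ over $V$ gives $|T(E,N)|\le2N$. Summing $n_V-|E|^2/q$ gives $|T(E,N)|\le2qN/|E|$.
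\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{th:main}]
Let $L_0$ be the factor in Theorem~\ref{th:linearize}, and let $r\ge|T(E,N)|-1$ be the number of nonvertical directions in $T(E,N)$. We prove the bound with $L=L_0^2$. There is nothing to prove if $r\le L_0^3N/k$. If $L_0N\ge q$, then Theorem~\ref{th:chen} gives $r\le2L_0N/k$. So we may assume that $r>L_0^3N/k\ge L_0^3$ and $L_0N<q$.

Let $\Lambda$ be the subgroup given by Theorem~\ref{th:linearize}. On the $r/2$ slopes provided there, $|\pi_\sigma(\Lambda)|$ takes at most $1+\log_p(L_0N)\le L_0$ values. So at least $r/(2L_0)\ge2$ of these slopes have the same values
\[
|\pi_\sigma(\Lambda)|=p^\omega\le L_0N,\qquad|\Lambda\cap\ker\pi_\sigma|=p^\alpha\ge\max\{2,k/L_0\}.
\]
By Theorem~\ref{th:subgroup}, there is $m\mid\nu$ such that
\[
2\le\frac r{2L_0}<2p^{\,m(\lfloor\omega/m\rfloor-\lceil\alpha/m\rceil+1)}\le2\,\Phi_{p^m}(k/L_0,\,L_0N).
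\]
Since $\omega<\nu$ and $\alpha\ge1$, the first two inequalities rule out $m=\nu$. Hence $p^m$ is the order of a proper subfield, and the bound follows from the monotonicity of $\Phi$.
\end{proof}

The examples are versions of the usual grid construction for the Szemer\'edi--Trotter theorem. The first is built from intervals and the second from a subfield.

\begin{proof}[Proof of the lower bound in Theorem \ref{th:main}]
Write $\F_q=\F_p(t)$. For a real number $1\le x<q$, put $n=\lfloor\log_px\rfloor$ and
\[
\Sigma(x)=\bigl\{c_0+c_1t+\dots+c_nt^n:\ c_0,\dots,c_{n-1}\in\F_p,\ \ c_n\in\{0,1,\dots,\lfloor x/p^n\rfloor-1\}\bigr\}.
\]
Then $x/2\le|\Sigma(x)|\le x$ and $|\Sigma(x)+\Sigma(x)|\le2x$. Also $\Sigma(x)\Sigma(x')\subset\Sigma(xx')$ when $xx'<q$.

Take $E=\Sigma(k)\times\Sigma(N/2)$, so that $|E|\ge kN/8$. For $\sigma\in\Sigma(\max\{1,N/(2k)\})$, the set $\pi_{-\sigma}(E)$ lies in $\Sigma(N/2)+\Sigma(N/2)$. Hence $|T(E,N)|\ge N/(4k)$. This suffices unless $\Phi_h(k,N)>N/k\ge1$ for some proper subfield $\F_h$.

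In that case, take the $h$ for which $\Phi_h(k,N)$ is largest. Put $\omega=\lfloor\log_hN\rfloor$ and $\alpha=\lceil\log_hk\rceil$, so that $1\le\alpha\le\omega<[\F_q:\F_h]$. Let $\mathcal P_n$ be the $\F_h$-span of $1,t,\dots,t^{n-1}$. Let $B$ be a union of $\lfloor N/h^\omega\rfloor$ cosets of $\mathcal P_\omega$, and take $E=\mathcal P_\alpha\times B$. Then $|E|\ge kN/2$, and $\pi_\sigma(E)=B$ for every $\sigma\in\mathcal P_{\omega-\alpha+1}$. Hence $|T(E,N)|\ge\Phi_h(k,N)\ge\Phi(k,N)/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For the first part, we may assume that $p$ is large in terms of $\nu,a,s$ and, after passing to a subset, that $|E|=\lceil p^a\rceil$. We may also assume that $|E|\le p^{2s}$, since otherwise there is at most one exceptional direction. Apply Theorem~\ref{th:main} with $N=p^s$. As $L\ll_\nu1$, for $h=p^m$ we have $\lfloor\log_h(LN)\rfloor=\lfloor s/m\rfloor$ and $\lceil\log_h(k/L)\rceil=\lceil(a-s)/m\rceil$, which gives the stated exponent. The second part follows from $\Phi_h(k,N)\le hN/k$ and $L\ll_\epsilon N^\epsilon$.
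\end{proof}

\end{document}
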